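# A Gap-ETH-Tight Approximation Scheme for Euclidean k-Median and k-Means

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge 2$ we give a deterministic $(1+\varepsilon)$-approximation algorithm for $k$-median and $k$-means in $\mathbb R^d$ with running time
$$O(n\log n)+2^{O(1/\varepsilon^{d-1})}\,k\log^{8}n .$$
Earlier near-linear schemes had an additional $\operatorname{polylog}(1/\varepsilon)$ factor in the exponent, or worse. Our exponent matches, up to a constant factor, the Gap-ETH lower bound of Cohen-Addad, Karthik C. S., Saulpic and Schwiegelshohn for the discrete problems. This settles the question posed in their paper. The algorithm also handles the continuous problems and every fixed integer power of the distance.

## 1. Introduction

Fix integers $d\ge2$ and $z\ge1$. All hidden constants depend only on $d$ and $z$.

An instance of *$(k,z)$-clustering* consists of a multiset $P\subset\mathbb R^d$ of clients, a set $F$ of candidate centers, and an integer $1\le k\le |P|$. In the *discrete* problem $F$ is finite and $n=|P|+|F|$. In the *continuous* problem $F=\mathbb R^d$ and $n=|P|$. A *solution* is a nonempty set $S\subseteq F$ with $|S|\le k$, and
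$$\operatorname{cost}(S)=\sum_{p\in P}\operatorname{dist}(p,S)^z .$$
The minimum cost is $\mathrm{OPT}$. The cases $z=1$ and $z=2$ are $k$-median and $k$-means.

### Previous results

Arora, Raghavan and Rao [1] gave the first approximation scheme for planar $k$-median. The main near-linear schemes are listed below. All three are randomized.

| Source | Problem | Running time |
|---|---|---|
| Kolliopoulos, Rao [12] | $k$-median | $2^{O(\varepsilon^{1-d}\log^{d-1}(1/\varepsilon))}\,n\log^{d+6}n$ |
| Cohen-Addad, Feldmann, Saulpic [6] | both | $2^{(1/\varepsilon)^{O(d^2)}}\,n\operatorname{polylog}n$ |
| Cohen-Addad, Karthik, Saulpic, Schwiegelshohn [7] | both | $2^{O(\varepsilon^{1-d}\log^{d}(1/\varepsilon))}\,n\operatorname{polylog}n$ |

The paper [7] also proves a lower bound. Under Gap-ETH, for each $d\ge2$ there is $c>0$ such that neither discrete $k$-median nor discrete $k$-means has an approximation scheme with running time $2^{c/\varepsilon^{d-1}}\operatorname{poly}(n)$. Its Question 1.1 asks whether time $2^{O(1/\varepsilon^{d-1})}n^{O(1)}$ is achievable, as it is for Euclidean TSP [11].

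### Our result

**Theorem 1.** *There is a deterministic algorithm that, given $\varepsilon\in(0,1)$ and an instance of discrete or continuous $(k,z)$-clustering in $\mathbb R^d$, returns a solution of cost at most $(1+\varepsilon)\mathrm{OPT}$ in time*
$$O(n\log n)+2^{O(1/\varepsilon^{d-1})}\,k\log^8 n .$$

Together with the lower bound of [7], this shows that under Gap-ETH the optimal dependence on $\varepsilon$ for discrete $k$-median and $k$-means is $2^{\Theta(1/\varepsilon^{d-1})}$. Theorem 1 improves the algorithm of [7] in two further respects: it is deterministic, and the exponential factor multiplies $k$ rather than $n$. We do not prove a new lower bound.

### The idea

We do not route clients through portals. Instead we cut space into quadtree cells whose size is comparable to their distance from the solution. Each such cell keeps a short *list* of small boxes that contain centers. A client pays for rounding only once, when it reads the list of its own cell.

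The precision of a list depends on the position of its cell in the quadtree. Roughly, a cell of side $r$ has *slack* $u$ if the smallest quadtree cell containing its neighborhood has side $r/(\varepsilon u)$. We give such a cell relative error $u^{-3/2}$. This choice makes two sums over powers of two converge.

* **Error.** Slack $u$ occurs with probability $O(\varepsilon u)$. The expected relative error is therefore $\sum_u O(\varepsilon u)\,u^{-3/2}=O(\varepsilon)$.
* **Information.** Relative error $\eta$ requires only $O(\eta^{-(d-1)/2})$ boxes. Among the cells of side $v\varepsilon L\le L$, only $O((\varepsilon v)^{1-d})$ have lists crossing the boundary of a given cell of side $L$, and their slack is at most $v$. These lists take $\sum_v O((\varepsilon v)^{1-d}\,v^{3(d-1)/4}\log 2v)=O(\varepsilon^{1-d})$ bits in total.

The variable-precision lists and the dynamic program over them are the new ingredients. The following ideas are borrowed, and we prove them in the form we need.

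* The bound $O(\eta^{-(d-1)/2})$ comes from approximate Voronoi diagrams [2, 3].
* Moving badly cut clients, opening badly cut centers of a reference solution, and iterating to improve that solution are from [6]. Serving a rare unlucky client through its reference center at constant-factor cost follows [7].
* Diagonal shifts with an odd denominator were used by Chan [5].
* Section 6 adapts standard coreset and candidate-set constructions [9, 10, 13].

We use two deterministic results as black boxes.

* **(E1)** [4] One can preprocess $n$ points of $\mathbb R^d$ in time $O(n\log n)$ so that a 2-approximate nearest neighbor of any query point is found in time $O(\log n)$.
* **(E2)** [8] The optimal $k$-center radius of $n$ points of $\mathbb R^d$ can be approximated within a constant factor in time $O(n\log n)$.

We work in the real RAM with square roots, using the floor function to locate points in grids. It suffices to obtain ratio $1+O(\varepsilon)$. We therefore assume throughout that $1/\varepsilon$ is a power of two and that $\varepsilon$ is below a sufficiently small constant. A *power of two* always means $2^i$ for an integer $i\ge0$.

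## 2. Lattice instances and the quadtree

A *lattice instance* is a discrete instance with at most $n$ clients in which all clients and candidates lie in $(2\mathbb Z)^d\cap[0,\Delta)^d$, where $\Delta$ is a power of two. Coincident clients are stored once, with their multiplicity. Sums over $P$ count multiplicities. Let $N$ be the number of distinct points of $P\cup F$, and let $H=\log_2(n\Delta/\varepsilon)$.

Sections 2–5 prove the following statement.

**Proposition 2.** *There is a constant $c_1$ such that, given a lattice instance and any solution $A$, one can deterministically compute a solution of cost at most $\mathrm{OPT}+c_1\varepsilon\operatorname{cost}(A)$ in time $2^{O(\varepsilon^{1-d})}NH^5$.*

We assume $|F|>k$, since otherwise $F$ itself is optimal. Put
$$M=1/\varepsilon-1,\qquad L_0=\Delta/\varepsilon,\qquad T=2L_0/\varepsilon .$$
The *shift* is $\tau=jT/M$, with $j$ uniform in $\{0,\dots,M-1\}$. Randomness is used only in the analysis, as the algorithm tries all $M$ shifts.

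For a power of two $r\le T$, a *cell of side $r$* is a set
$$\prod_{i=1}^d\big[\tau+m_ir,\ \tau+(m_i+1)r\big),\qquad m_i\in\mathbb Z.$$
Any two cells are nested or disjoint. We write $Q_r(x)$ for the cell of side $r$ containing a point, or a smaller cell, $x$. The integer points of a cell of side $r$ form a set of diameter $\sqrt d\,(r-1)$. For a cube $W$, we write $\lambda W$ for the concentric cube scaled by $\lambda$.

Since $M$ is odd, $T/r$ is invertible modulo $M$. Hence $\tau+r\mathbb Z$ is uniformly distributed over the $M$ cosets of $r\mathbb Z$ in $(r/M)\mathbb Z$. As $L_0/M>\Delta$, it follows that $[0,\Delta)^d$ lies in a single cell $Q_0$ of side $L_0$, called the *root*. Let $\mathcal T$ be the tree of cells contained in $Q_0$ that meet $P\cup F$. It has height at most $H$ and $O(NH)$ nodes.

**Lemma 3.** *Fix a closed axis-parallel cube of side $t$ and a power of two $L\le T$. The probability that the cube is not contained in one cell of side $L$ is at most $d(t/L+2\varepsilon)$.*

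*Proof.* An interval $[x,x+t]$ is split exactly when $(x,x+t]$ meets $\tau+L\mathbb Z$. The interval $(x,x+t]$ contains at most $tM/L+1$ points of $(L/M)\mathbb Z$. Each of them belongs to $\tau+L\mathbb Z$ with probability $1/M$, and $1/M\le2\varepsilon$. Take a union bound over these points and over the $d$ coordinates. ∎

## 3. Describing a solution by lists

### 3.1 Few centers suffice for a well-separated cube

**Lemma 4.** *There is a constant $c_0\ge1$ with the following property. Let $W$ be an axis-parallel cube of side $r$, let $S$ be a finite nonempty set disjoint from $3W$, and let $0<\eta\le1$. Then some $S'\subseteq S$ with $|S'|\le c_0\eta^{-(d-1)/2}$ satisfies*
$$\operatorname{dist}(x,S')\le\operatorname{dist}(x,S)+\eta r\qquad\text{for all }x\in W .$$

*Proof.* Let $h=r\sqrt{\eta/2}$. Choose a set $Y$ of $O(\eta^{-(d-1)/2})$ points such that every point of the boundary of $2W$ is within distance $h$ of $Y$. Let $S'$ consist of one nearest point of $S$ for each $y\in Y$.

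Fix $x\in W$. Let $s\in S$ be nearest to $x$, and put $e=(s-x)/|s-x|$. The segment $xs$ meets the boundary of $2W$ at a point $q$. Both $a=|q-x|$ and $b=|s-q|$ are at least $r/2$. Take $y=q+w\in Y$ with $|w|\le h$. The inequality $\sqrt{a^2+t}\le a+t/(2a)$ gives
$$|y-x|\le a+\langle e,w\rangle+\frac{h^2}{2a},\qquad |s-y|\le b-\langle e,w\rangle+\frac{h^2}{2b}.$$
Since $\operatorname{dist}(y,S')\le|y-s|$, adding these inequalities yields
$$\operatorname{dist}(x,S')\le a+b+2h^2/r=|x-s|+\eta r. \qquad ∎$$

### 3.2 Slack, boxes and lists

The definitions in this subsection depend on the shift but not on any solution. Put
$$\kappa=\lceil4\sqrt d\,\rceil+2,\qquad K=(\kappa+1)\sqrt d.$$
Let $W\subseteq Q_0$ be a cell of side $r$. Its *neighborhood* is $W^+=(2\kappa+1)W$, which is a union of cells of side $r$.

The *slack* $u(W)$ is the largest power of two $u\le1/\varepsilon$ such that $W^+$ lies in one cell of side $r/(\varepsilon u)$. If there is no such $u$, set $u(W)=1$. Define
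$$\eta(W)=u(W)^{-3/2},\qquad \beta(W)=\max\{1,\ r/u(W)^2\}.$$

* A *box for $W$* is a cell of side $\beta(W)$ contained in $W^+\cap Q_{2r/\varepsilon}(W)$.
* A *list for $W$* is a possibly empty set of at most $c_0\,u(W)^{3(d-1)/4}$ boxes for $W$.

Writing $u=u(W)$, there are $O(u^{2d})$ boxes for $W$. Hence
$$\log_2(\text{number of lists for }W)=O\big(u^{3(d-1)/4}\log(2u)\big).\tag{1}$$

**Lemma 5.** *For a fixed point $x\in[0,\Delta)^d$ and a fixed power of two $r\le L_0$, we have $\mathbb E\,[\eta(Q_r(x))]=O(\varepsilon)$.*

*Proof.* Let $W=Q_r(x)$ and suppose $u(W)=u$. Since $W^+$ does not fit in a cell of side $r$, we have $u\le1/(2\varepsilon)$. By the definition of slack, $W^+$ does not lie in one cell of side $r/(2\varepsilon u)$. Neither does the fixed closed cube of side $2(\kappa+1)r$ centered at $x$, because it contains $W^+$.

Lemma 3 now gives $\Pr[u(W)=u]=O(\varepsilon u)$. Summing over powers of two,
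$$\mathbb E[\eta(W)]\le\sum_u O(\varepsilon u)\,u^{-3/2}=O(\varepsilon).\qquad ∎$$

For a set $\sigma$ of cells, define
$$\operatorname{ub}(x,\sigma)=\min_{B\in\sigma}\ \max_{y\in B\cap\mathbb Z^d}|x-y|,\qquad \operatorname{ub}(x,\emptyset)=\infty .$$
If every cell of $\sigma$ meets a solution $S$, then $\operatorname{dist}(x,S)\le\operatorname{ub}(x,\sigma)$.

### 3.3 The lists of a solution

Fix a solution $S$. A cell $W\in\mathcal T$ of side $r$ is *active* if
$$S\cap3W\cap Q_{r/\varepsilon}(W)\ne\emptyset .$$
Every cell of $\mathcal T$ that meets $S$ is active, including the root. The parent of an active cell is active.

A non-root cell of $\mathcal T$ is *terminal* if its parent is active and the cell itself is inactive or has side 1. Each $x\in P\cup F$ lies in exactly one terminal cell, denoted $W(x)$. If $Q_r(x)$ is active, then $W(x)$ has side at most $r$.

**Lemma 6.** *Each terminal cell $W$, of side $r$, has a nonempty list $\mathcal L(W)$ whose boxes all meet $S$ and which satisfies the following.*

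*(a) $\operatorname{ub}(x,\mathcal L(W))\le Kr$ for all $x\in W$.*

*(b) $\operatorname{ub}(x,\mathcal L(W))\le\operatorname{dist}(x,S)+K\eta(W)\,r$ for all $x\in W\cap(P\cup F)$.*

*(c) If $W$ is active, then $W$ is a unit cell containing a point of $S$, and $\mathcal L(W)=\{W\}$.*

*Proof.* Property (a) holds for every nonempty list, since its boxes lie in $W^+$.

Suppose $W$ is active. Then $r=1$, and $W$ contains a point $x\in P\cup F$. This is the only point of $(2\mathbb Z)^d$ in $3W$, so $x\in S$. The set $\{W\}$ is a list for $W$, and $\operatorname{ub}(x,\{W\})=0$. This proves (b) and (c) in this case.

Now suppose $W$ is inactive. Its parent $W'$ is active, and $3W'\subseteq7W$. So there is a point $s\in S\cap7W\cap Q_{2r/\varepsilon}(W)$. In particular,
$$\operatorname{dist}(x,S)\le4\sqrt d\,r\qquad\text{for all }x\in W.$$

If $u(W)=1$, then $Q_r(s)$ is a box for $W$. Take $\mathcal L(W)=\{Q_r(s)\}$. Since $\eta(W)=1$, (b) follows from (a).

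If $u(W)>1$, then $W^+\subseteq Q_{r/\varepsilon}(W)$, so inactivity means $S\cap3W=\emptyset$. Apply Lemma 4 with $\eta=\eta(W)$ to obtain $S'$, of size at most $c_0u(W)^{3(d-1)/4}$. For any $x\in W$, the nearest point of $S'$ is within $(4\sqrt d+1)r<\kappa r$ of $x$, and hence lies in $W^+$.

Let $\mathcal L(W)$ consist of the cells of side $\beta(W)$ that meet $S'\cap W^+$. This is a list for $W$. Replacing a point by the farthest integer point of its box adds at most
$$\sqrt d\,(\beta(W)-1)\le\sqrt d\,r/u(W)^2\le\sqrt d\,\eta(W)\,r$$
to a distance. Since $1+\sqrt d\le K$, (b) follows. ∎

For $x\in P\cup F$, define the *estimate*
$$g_S(x)=\operatorname{ub}\big(x,\mathcal L(W(x))\big).$$
By (c), $g_S(x)=0$ whenever $x\in S$.

## 4. A solution whose estimated cost is nearly optimal

Let $A$ be the solution given in Proposition 2. Before choosing the shift, use (E1) to find for each client location $p$ a center $a(p)\in A$ with
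$$\alpha_p:=|p-a(p)|\le2\operatorname{dist}(p,A).$$

For $\rho\ge0$, let $[\rho]$ be the least power of two that is at least $\max\{1,\rho\}$. Say that $(x,\rho)$ is *cut* if the closed ball of radius $\rho$ about $x$ is not contained in one cell of side $[\rho]/\varepsilon$. All radii below are at most $6\sqrt d\,\Delta$, so $2[\rho]\le L_0$ because $\varepsilon$ is small. For fixed $x$ and $\rho$, Lemma 3 gives
$$\Pr[(x,\rho)\text{ is cut}]\le4d\varepsilon.\tag{2}$$

Define
$$\tilde p=\begin{cases}a(p)&\text{if }(p,\alpha_p)\text{ is cut},\\ p&\text{otherwise,}\end{cases}\qquad\qquad \delta_p=|p-\tilde p| .$$
The algorithm can compute these quantities, and $\tilde p\in P\cup F$. The *estimated cost* of a solution $S$ is
$$\operatorname{est}(S)=\sum_{p\in P}\big(\delta_p+g_S(\tilde p)\big)^z .$$

**Lemma 7.** *There is a solution $S^*$, depending on the shift, with*
$$\mathbb E[\operatorname{est}(S^*)]\le\mathrm{OPT}+O(\varepsilon)\operatorname{cost}(A).$$

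*Proof.* Fix an optimal solution $C$ with exactly $k$ centers. This choice and all tie-breaking are independent of the shift. Let $C(x)$ be the center of $C$ nearest to $x$, and let $C_x=|x-C(x)|$. Put
$$R_p=\alpha_p+C_p,\qquad \Phi=\sum_{p\in P}R_p^z=O(\operatorname{cost}(A)).$$
The *price* of $c\in C$ is $\sum_{p:\,C(p)=c}R_p^z$. The prices sum to $\Phi$.

**Step 1: construction of $S^*$.** Put each center of $C$ in the *group* of its nearest center of $A$. If the group of $a\in A$ is nonempty, its *leader* is the member closest to $a$. Call the other centers of $C$ *spare*, and let $m$ be their number. There are $k-m$ nonempty groups, so at most $m$ groups are empty.

Call $a\in A$ *bad* if $(a,3C_a)$ is cut. Let $b\le m$ be the number of bad centers whose group is empty. Let $X\subseteq C$ consist of the leaders of the other bad centers, together with the $b$ cheapest spare centers. Define
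$$S^*=(C\setminus X)\cup\{a\in A: a\text{ is bad}\}.$$
The number of bad centers equals $|X|$, so $S^*$ is a solution for every shift.

By (2), each leader lies in $X$ with probability at most $4d\varepsilon$, and $\mathbb E[b]\le4d\varepsilon m$. If $m>0$, the $b$ cheapest spare centers carry at most a $b/m$ fraction of the total price of the spare centers. Hence
$$\mathbb E[\text{total price of }X]\le4d\varepsilon\,\Phi.\tag{3}$$

We also have
$$\operatorname{dist}(a,S^*)\le3C_a\qquad\text{for every }a\in A.\tag{4}$$
Indeed, let $C(a)$ belong to the group of $a'$, with leader $\ell$. Then $|\ell-a'|\le|C(a)-a'|\le C_a$. Thus both $a'$ and $\ell$ are within $3C_a$ of $a$, and at least one of them is in $S^*$.

From now on, active cells, terminal cells and $g=g_{S^*}$ refer to $S^*$.

**Step 2: a bound valid for every client and every shift.** For a power of two $r\le L_0$, write $x\sim_r y$ if $|x-y|\le r$ and $Q_{r/\varepsilon}(x)=Q_{r/\varepsilon}(y)$. The definitions give three facts.

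* If $(x,\rho)$ is not cut and $|x-y|\le\rho$, then $x\sim_ry$ for all $r\ge[\rho]$.
* If $x\sim_ry$ and $y\sim_rw$, then $x\sim_{2r}w$.
* If $x\in P\cup F$ and $x\sim_rs$ for some $s\in S^*$, then $Q_r(x)$ is active. Hence $W(x)$ has side at most $r$.

Fix a client $p$, and put $a=a(p)$ and $r=[3R_p]$. Note that $C_a\le R_p$.

Either $\tilde p=a$, or $\tilde p=p$ and $(p,\alpha_p)$ is not cut. In both cases $\tilde p\sim_ra$. Moreover, $a\sim_rs$ for some $s\in S^*$: take $s=a$ if $a$ is bad, and use (4) otherwise. Therefore $W(\tilde p)$ has side at most $2r$.

If $R_p>0$, then $R_p\ge2$ and so $2r\le12R_p$. Lemma 6(a) gives
$$\delta_p+g(\tilde p)\le(1+12K)\,R_p.\tag{5}$$
If $R_p=0$, then $p=\tilde p=a$, and this point lies in $S^*$ by (4). So (5) holds in that case too.

**Step 3: unlucky clients.** Call $p$ *lucky* if neither $(p,\alpha_p)$ nor $(p,C_p)$ is cut, and $C(p)\notin X$. By (2) and (3),
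$$\mathbb E\sum_{p\text{ unlucky}}R_p^z\le12d\varepsilon\,\Phi .$$
By (5), unlucky clients contribute $O(\varepsilon\Phi)$ to $\mathbb E[\operatorname{est}(S^*)]$.

**Step 4: lucky clients.** Let $I_p$ be the set of powers of two in $(C_p/K,\,2C_p]$. It has $O(1)$ elements and does not depend on the shift. A lucky client has $\tilde p=p$ and $\delta_p=0$. We claim that it satisfies
$$g(p)^z\le C_p^z\Big(1+O(1)\sum_{r\in I_p}\eta(Q_r(p))\Big).\tag{6}$$

We have $C(p)\in S^*$. If $C_p=0$, then $g(p)=0$. Otherwise $p\sim_{[C_p]}C(p)$, so the side $r$ of $W(p)$ is at most $[C_p]\le2C_p$. There are two cases.

* If $r\le C_p/K$, Lemma 6(a) gives $g(p)\le C_p$.
* If $r\in I_p$, Lemma 6(b) gives $g(p)\le C_p\big(1+2K\eta(Q_r(p))\big)$.

Since $\eta\le1$, (6) follows in both cases.

The right side of (6) is nonnegative and is defined whether or not $p$ is lucky. It does not involve $S^*$, and by Lemma 5 its expectation is at most $(1+O(\varepsilon))C_p^z$. So lucky clients contribute at most $(1+O(\varepsilon))\mathrm{OPT}$ in expectation. Adding Step 3 and using $\mathrm{OPT}\le\operatorname{cost}(A)$ proves the lemma. ∎

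## 5. The dynamic program

Fix a shift.

### 5.1 States

Let $Q\in\mathcal T$. A pair of cells $(W,B)$ *crosses* $Q$ if exactly one of $W$ and $B$ is contained in $Q$. A cell $W\subseteq Q_0$ is *relevant* to $Q$ if $(W,B)$ crosses $Q$ for some box $B$ for $W$.

A *state* of $Q$ is a set $\sigma$ of cells formed as follows: choose one list for each cell relevant to $Q$, take the union of these lists, and optionally add $Q$ itself. The members of $\sigma$ contained in $Q$ are its *promises*. The other members are its *assumptions*. The intended meaning is that every member contains an open center.

**Lemma 8.** *Each $Q\in\mathcal T$ has $2^{O(\varepsilon^{1-d})}$ states, each of size $\operatorname{poly}(1/\varepsilon)$. They can be enumerated in time $2^{O(\varepsilon^{1-d})}$.*

*Proof.* Let $Q$ have side $L$. Let $W$ be a relevant cell of side $r$, and let $B$ be a box for $W$ such that $(W,B)$ crosses $Q$. Any cell containing $W\cup B$ meets $Q$ and is not contained in $Q$. It therefore has side at least $2L$. We make four observations.

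1. The cell $Q_{2r/\varepsilon}(W)$ contains $W\cup B$. Hence $r\ge\varepsilon L$, and $v:=r/(\varepsilon L)$ is a power of two.
2. If $u(W)>1$, a cell of side $r/(\varepsilon u(W))$ contains $W^+\supseteq W\cup B$. Hence $u(W)\le v$. This also holds when $u(W)=1$.
3. One of $W,B$ lies in $Q$, and $\beta(W)\le r$, so $\beta(W)\le L$. Since $\beta(W)\ge\varepsilon^2r$, we get $r\le L/\varepsilon^2$.
4. The cube $W^+$ meets both $Q$ and its complement, so $W$ is within distance $O(r)$ of the boundary of $Q$. There are $O(1+(L/r)^{d-1})$ such cells of side $r$.

By (1), the relevant cells with $r\le L$ contribute at most
$$\sum_{v=1,2,4,\dots,1/\varepsilon}O\Big((\varepsilon v)^{1-d}\,v^{3(d-1)/4}\log(2v)\Big)
\le O(\varepsilon^{1-d})\sum_{i\ge0}\frac{i+1}{2^{\,i(d-1)/4}}=O(\varepsilon^{1-d})$$
to the logarithm of the number of states.

There are $O(\log(1/\varepsilon))$ relevant cells with $r>L$, each of slack at most $1/\varepsilon$. They contribute
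$$O\big(\varepsilon^{-3(d-1)/4}\log^2(1/\varepsilon)\big)=O(\varepsilon^{1-d}).$$
Both estimates use $d\ge2$. The option of adding $Q$ contributes one more bit.

Finally, observations 1, 3 and 4 leave only $\operatorname{poly}(1/\varepsilon)$ cells to test for relevance, each with $\operatorname{poly}(1/\varepsilon)$ boxes. This gives the bounds on size and enumeration time. ∎

### 5.2 Derivations

Let $\sigma$ be a state of $Q$. A *derivation* of $(Q,\sigma)$ opens a set of centers and has a value. It is defined recursively and has one of two forms.

**Stop.** Either $\sigma$ has no promises and nothing is opened, or $Q$ is a unit cell containing a candidate and that candidate is opened. The value is
$$\sum_{p:\ \tilde p\in Q}\big(\delta_p+\operatorname{ub}(\tilde p,\sigma)\big)^z .$$

**Split.** The cell $Q$ has side greater than 1, and its children in $\mathcal T$ are $Q^1,\dots,Q^t$. The derivation consists of derivations of pairs $(Q^i,\sigma_i)$, for $1\le i\le t$, such that:

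* **(C1)** every promise of $\sigma$ contains a promise of some $\sigma_i$;
* **(C2)** every assumption of every $\sigma_i$ is an assumption of $\sigma$ or a promise of some $\sigma_j$.

The opened sets are united and the values are added.

A *full derivation* is a derivation of $(Q_0,\{Q_0\})$.

**Lemma 9 (soundness).** *The set $S$ opened by a full derivation is nonempty, and $\operatorname{cost}(S)$ is at most the value of the derivation.*

*Proof.* Every promise in the derivation meets $S$. This is immediate at Stop nodes, where the only possible promise is a unit cell whose candidate is opened. It propagates upward by (C1). In particular, $Q_0$ meets $S$.

The root has no assumptions. By (C2) and induction downward, every assumption also meets $S$.

Each $\tilde p$ lies in the cell of exactly one Stop node $(Q,\sigma)$, and there
$$\operatorname{dist}(p,S)\le\delta_p+\operatorname{dist}(\tilde p,S)\le\delta_p+\operatorname{ub}(\tilde p,\sigma).$$
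Raise this to the power $z$ and sum over clients. ∎

**Lemma 10 (completeness).** *For every solution $S$, some full derivation opens exactly $S$ and has value at most $\operatorname{est}(S)$.*

*Proof.* Use the terminal cells and lists of $S$ from Section 3.3. We stop at terminal cells and split at their proper ancestors. The state $\sigma(Q)$ of such a cell $Q$ consists of:

* every $B$ such that, for some terminal cell $W$, we have $B\in\mathcal L(W)$ and $(W,B)$ crosses $Q$;
* the cell $Q$ itself, if it meets $S$.

Subsets of lists are lists, so $\sigma(Q)$ is a state. All its members meet $S$. All terminal cells and listed boxes lie in $Q_0$, so $\sigma(Q_0)=\{Q_0\}$.

*Condition (C1).* Let $B$ be a promise of $\sigma(Q)$. If $B=Q$, some child of $Q$ meets $S$, and that child is a promise of its own state. Otherwise $B\in\mathcal L(W)$ for some $W\not\subseteq Q$, and $B$ lies in a child $Q'$ of $Q$. This child meets $S$, so it belongs to $\mathcal T$. The pair $(W,B)$ crosses $Q'$, so $B$ is a promise of $\sigma(Q')$.

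*Condition (C2).* Let $B$ be an assumption of $\sigma(Q')$ for a child $Q'$ of $Q$. Then $B\in\mathcal L(W)$ for some $W\subseteq Q'$. If $B\not\subseteq Q$, then $B$ is an assumption of $\sigma(Q)$. Otherwise, since $B$ is no larger than $W$, it lies in another child $Q''\in\mathcal T$. Then $(W,B)$ crosses $Q''$, so $B$ is a promise of $\sigma(Q'')$.

*Stop nodes.* Let $W$ be terminal. If $W$ is inactive, it contains no point of $S$. So $\sigma(W)$ has no promises, and we open nothing. Also, no box of $\mathcal L(W)$ lies in $W$, so $\mathcal L(W)\subseteq\sigma(W)$.

If $W$ is active, Lemma 6(c) shows that it is a unit cell containing a point of $S$. We open that point. Again $\mathcal L(W)=\{W\}\subseteq\sigma(W)$.

Every point of $S$ lies in an active terminal cell, so exactly $S$ is opened. For $\tilde p\in W$, the inclusion $\mathcal L(W)\subseteq\sigma(W)$ gives $\operatorname{ub}(\tilde p,\sigma(W))\le g_S(\tilde p)$. The value is therefore at most $\operatorname{est}(S)$. ∎

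### 5.3 Proof of Proposition 2

Discard derivations of infinite value. Every remaining value is zero or lies in $[1,2^{O(H)}]$.

Let $\xi=\varepsilon/(2^{d+2}H)$. The *rounded value* of a derivation is computed as follows. At a Split node, add the children's rounded values one at a time, in a fixed order. After each such addition, and after evaluating each Stop node, round any nonzero result up to an integer power of $1+\xi$.

Each term undergoes at most $2^{d+1}H$ roundings. So the rounded value lies between the true value and $1+\varepsilon$ times the true value. There are $\Gamma=O(H^2/\varepsilon)$ possible rounded values, and we tabulate their rounded pairwise sums in advance.

For every $Q\in\mathcal T$, every state $\sigma$ of $Q$ and every rounded value, we compute the least number of centers opened by a derivation of $(Q,\sigma)$ with that rounded value. We proceed bottom-up and store back-pointers.

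* **Stop derivations** are evaluated directly. Each point $\tilde p$ lies in $O(H)$ cells, so this takes total time $2^{O(\varepsilon^{1-d})}NH^2$, including rounding.
* **Split derivations** are handled by enumerating the states of $Q$ and of its at most $2^d$ children. By Lemma 8 there are $2^{O(\varepsilon^{1-d})}$ tuples. For each tuple we test (C1) and (C2) in time $\operatorname{poly}(1/\varepsilon)$. We then combine the children's tables one at a time, in time $O(\Gamma^2)$. This is correct because center counts add, and the rounded value depends only on the children's rounded values.

Since $|\mathcal T|=O(NH)$, the total time is $2^{O(\varepsilon^{1-d})}NH^5$. Repeating the computation for all $M<1/\varepsilon$ shifts preserves this bound.

Among all shifts, take a full derivation of least rounded value that opens at most $k$ centers, and output its centers. By Lemma 7, some shift has $\operatorname{est}(S^*)\le\mathrm{OPT}+O(\varepsilon)\operatorname{cost}(A)$. By Lemmas 9 and 10, the output is a solution of cost at most
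$$(1+\varepsilon)\big(\mathrm{OPT}+O(\varepsilon)\operatorname{cost}(A)\big)\le\mathrm{OPT}+c_1\varepsilon\operatorname{cost}(A).\qquad ∎$$

**Corollary 11.** *A $(1+O(\varepsilon))$-approximation for a lattice instance can be computed deterministically in time $2^{O(\varepsilon^{1-d})}NH^6$.*

*Proof.* We may assume $c_1\varepsilon\le1/2$. Start with any single candidate, which has cost $2^{O(H)}$. Apply Proposition 2 repeatedly, each time with the previous output as $A$. After $t$ rounds the cost is at most
$$\frac{\mathrm{OPT}}{1-c_1\varepsilon}+2^{O(H)-t}.$$
For a suitable $t=O(H)$, this is at most $(1+2c_1\varepsilon)\mathrm{OPT}+\varepsilon$. Every nonzero cost is at least 1, so the claim follows, including when $\mathrm{OPT}=0$. ∎

## 6. Proof of Theorem 1

We reduce a general instance to a lattice instance with
$$N=O(k\varepsilon^{-2d}\Lambda^2),\qquad H=O(\Lambda),\qquad\text{where }\Lambda=\log_2(n/\varepsilon).$$

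Call $\operatorname{cost}(S)^{1/z}$ the *norm* of $S$, and let $\omega$ be the optimal norm of the original instance. By Minkowski's inequality, moving each client $p$ by distance $t_p$ changes the norm of any solution by at most $(\sum_pt_p^z)^{1/z}$. Moving every center by at most $t$ changes it by at most $nt$.

**Step 1: rounding.** Let $\rho$ be the optimal $k$-center radius of $P$, with centers anywhere in $\mathbb R^d$. Let $\mu=\max_p\operatorname{dist}(p,F)$, which is zero in the continuous case. Then
$$\max\{\rho,\mu\}\le\omega\le n(2\rho+\mu).$$
For the upper bound, choose one client in each cluster of an optimal $k$-center solution and open its nearest candidate.

Using (E1) and (E2), compute a number $D=\Theta(\rho+\mu)$ in time $O(n\log n)$. If $D=0$, the distinct client locations form a solution of cost zero, and we return it.

Otherwise rescale so that $D=n/\varepsilon$. Then $\omega=\Omega(n/\varepsilon)$ and $\omega=O(n^2/\varepsilon)$. Round all clients and candidates to $\mathbb Z^d$. In the continuous case this means taking $F=\mathbb Z^d$, represented implicitly. Norms change by $O(n)=O(\varepsilon\omega)$.

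Fix a power of two $G=\Theta(n^2/\varepsilon)$ with $G\ge4\omega$. Each of Steps 1–3 changes the optimal norm by $O(\varepsilon\omega)$, so it always stays at most $2\omega\le G/2$. In Steps 2 and 3, a *cube* is an ordinary half-open dyadic cube with side between 1 and $G$.

**Step 2: few client locations.** The *potential* of a cube of side $r>1$ is $r^z$ times the number of clients in it. Unit cubes have potential zero.

Start with the cubes of side $G$ that contain clients. There are $O(k)$ of them, because every client is within distance $G$ of an optimal center. Then repeat the following operation $J=\Theta(k\varepsilon^{-d}\Lambda)$ times: replace a cube of maximum potential by those of its children that contain clients. Stop early if all potentials are zero. Finally, move every client to the lower corner of its cube. This leaves $O(J)$ client locations.

To bound the movement, fix an optimal solution of the instance before this step. Call a cube of side $r$ *near* if it is within distance $r/\varepsilon$ of that solution, and *far* otherwise. There are $O(k\varepsilon^{-d}\Lambda)$ near cubes. We choose the constant in $J$ so that there are at most $J/2$ of them.

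A client at distance $t$ from the solution lies in a far cube of side $r$ only if $r\le\varepsilon t$. It therefore contributes at most $2(\varepsilon t)^z$ to the total potential of all far cubes. So that total is $O(\varepsilon^z\omega^z)$.

Let $\theta$ be the final maximum potential. The maximum potential never increases. If $\theta>0$, then $J$ distinct cubes of potential at least $\theta$ were split, and at least half of them were far. Thus $J\theta=O(\varepsilon^z\omega^z)$, and the $O(J)$ final cubes have total potential $O(\varepsilon^z\omega^z)$.

A client in a final cube of side $r$ moves by at most $\sqrt d\,r$, and it does not move if $r=1$. Hence the norm of every solution changes by $O(\varepsilon\omega)$.

**Step 3: few candidates.** Mark every cube that is within distance $r/\varepsilon$ of a current client location, where $r$ is the side of the cube. There are $O(J\varepsilon^{-d}\Lambda)$ marked cubes. If a marked cube has side less than $G$, its parent is marked.

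Call the marked unit cubes and the unmarked children of marked cubes *leaves*. The leaves partition the union of the marked cubes of side $G$. Keep one candidate from each leaf that contains any, and discard all other candidates. In the continuous case, keep the lower corner of each leaf.

Consider an optimal solution before this step, and a center $s$ of it that serves some client. Then $s$ is within distance $G$ of that client, so it lies in a leaf. If the leaf is a unit cube, $s$ is kept. Otherwise the leaf is unmarked, and its side $r$ satisfies $r<\varepsilon|p-s|$ for every client $p$. The candidate $s'$ kept in that leaf then satisfies
$$|p-s'|\le(1+\sqrt d\,\varepsilon)\,|p-s| .$$
So the optimal norm grows by a factor of at most $1+\sqrt d\,\varepsilon$. The instance is now discrete and has $N=O(k\varepsilon^{-2d}\Lambda^2)$ distinct points.

**Step 4: bounded coordinates.** On each axis, sort the coordinates of the remaining points. Shrink every gap larger than $G$ between consecutive values to exactly $G$. For two points $x,y$, either $x-y$ is unchanged, or their distance is at least $G$ both before and after. So any solution of norm less than $G$ in one of the two instances has the same norm in the other. This covers the optimal solutions and all $(1+O(\varepsilon))$-approximate solutions.

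Translate so that the smallest coordinate on each axis is zero, and double all coordinates. The result is a lattice instance with $\Delta=O(NG)$, so $H=O(\Lambda)$.

**Approximation ratio.** Apply Corollary 11 and map the chosen centers back to the original instance. By Steps 1–4, the resulting solution has norm at most $(1+O(\varepsilon))\omega$. Its cost is therefore at most $(1+O(\varepsilon))\mathrm{OPT}$.

**Running time.** In Steps 2 and 3, each input point descends through $O(\Lambda)$ levels. The remaining work consists of sorting, searching and heap operations on $O(n+N)$ objects. So the reduction takes time $O((n+N)\Lambda)$. Corollary 11 takes time
$$2^{O(\varepsilon^{1-d})}N\Lambda^6=2^{O(\varepsilon^{1-d})}\,k\log^8n,$$
since powers of $1/\varepsilon$ are absorbed in the exponential factor.

Finally, $n\Lambda=O(n\log n+\varepsilon^{-2})$, as one sees by considering $n\ge1/\varepsilon$ and $n<1/\varepsilon$ separately. Every step is deterministic. Dividing $\varepsilon$ by a suitable constant completes the proof of Theorem 1. ∎
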